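\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\dom}{{\rm dom}\,}
\newcommand{\mr}{{\mathbb R}}
\newcommand{\mc}{{\mathbb C}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Hi}{{\mathcal H}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\Li}{{\mathcal L}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Continuous Spectrum and Type III$_1$ Algebras in the Large $N$ Limit of Interacting Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
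We prove that a continuous spectrum and a von Neumann algebra of type III$_1$ emerge in the large $N$ limit of a class of interacting matrix quantum mechanical models, as predicted by Festuccia and Liu and by Leutheusser and Liu. The models have a fixed, sufficiently large number of fermionic $N\times N$ matrices, a mass term, and a quartic single trace interaction. All planar graphs contribute. At high temperature and non-zero 't Hooft coupling, however small the coupling is compared with the mass, we show that (i) the fluctuations of the $U(N)$ invariant single trace operators converge to generalized free fields, (ii) the spectral density of a generic such operator is positive at almost every real frequency, and (iii) these fields generate a type III$_1$ factor, tensored with an abelian algebra of conserved quantities.

The proof represents the planar time evolution on a spin chain of variable length. A commutator inequality shows that a cone of states of this chain grows exponentially for all times.
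\end{abstract}

\section{Introduction}

A limit of quantum systems may have properties that none of the systems has. Irreversibility is the standard example. A system with finitely many states is quasi-periodic, and it takes a thermodynamic limit to make its correlation functions decay. The limit in which the size $N$ of a set of matrix variables goes to infinity~\cite{th} is believed to have the same effect, although it involves no infinite volume.

Hollands~\cite{ho} formulated this limit directly for the algebra of $U(N)$ invariant observables, as formal power series in $1/N$ and the 't Hooft coupling. He found that the normalized traces commute up to terms of order $N^{-2}$, and he left the question of convergence aside. The quantum theory that remains at $N=\infty$ is thus that of the {\em fluctuations} of the traces. The von Neumann algebra of these fluctuations in a thermal state depends on the dynamics at arbitrarily late times, and formal series do not determine it. Indeed, Festuccia and Liu~\cite{fl} showed that thermal correlation functions have a discrete spectrum at every finite order of planar perturbation theory. They argued that, at high temperature, any non-zero coupling nevertheless produces a continuous spectrum on the whole real line. In holography this is the signature of a black hole horizon~\cite{ma,fl}. Leutheusser and Liu~\cite{ll} conjectured that the algebra of single trace operators is then of type III$_1$. Their conjecture is the starting point of much recent work on black hole entropy, see e.g.~\cite{wi}.

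The step from a continuous spectrum to type III$_1$ is well understood~\cite{aw,flmo,gs}. What has been missing is a proof that the dynamics of an interacting multi-matrix model produces such a spectrum. The available examples are solvable by design: they consist of a probe coupled to free matrices~\cite{ip,iop}, or to a system specified by representation theoretic data~\cite{gs}. To our knowledge there is no proof for a self-interacting multi-matrix model in which the full set of planar graphs has to be summed.

In this article we give such a proof. We treat fermionic matrices with many flavors, for an explicit family of quartic interactions and for all interactions close to these. As in~\cite{ho}, the group $U(N)$ is a global symmetry and the observables are its invariants. No singlet constraint is imposed on the states. We prove the emergence of type III$_1$ and of an absolutely continuous spectrum filling the real line. We do not prove the stronger prediction of~\cite{fl} that correlations decay completely, since we do not exclude additional singular spectrum.

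\medskip

The paper is organized as follows. Section~2 defines the models and states the theorem. In section~3 we derive bounds that are uniform in $N$ and construct the limiting fluctuation fields.

In section~4 we turn to matrix valued observables. In the thermal state they span a full Fock space, that is, a spin chain of variable length, on which the time evolution acts locally. The dynamics of the traces is recovered from a perturbation of this evolution at the two ends of the chain.

Section~5 contains the main estimate. It provides an operator $A$, essentially the growth rate of the length, whose time derivative exceeds a positive multiple of $A$ itself.

In section~6 we use it to construct a state that leaves every finite set of single trace operators faster than exponentially. A classical theorem of F.~and M.~Riesz then gives the spectrum. Section~7 relates the method to earlier work.

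\section{The model and the main result}

Let $\mathfrak C$ be the Clifford algebra generated by the entries of $D$ matrices $\psi_1,\dots,\psi_D$ of size $N\times N$, with
\begin{equation}\label{car}
\psi_{i,\mu\nu}^*=\psi_{i,\nu\mu},\qquad
\{\psi_{i,\mu\nu},\psi_{j,\kappa\lambda}\}=\frac2N\,\delta_{ij}\delta_{\mu\lambda}\delta_{\nu\kappa}.
\end{equation}
Latin indices are flavors and Greek indices are colors. Repeated colors are summed. We write $\Tr$ for the color trace, $\tr=N^{-1}\Tr$, and $\tau$ for the canonical tracial state of $\mathfrak C$. The Hamiltonian is $H=H_0+gH_1$, where
\begin{equation}
H_0=\frac{iN}{4}\sum M_{jk}\Tr\psi_j\psi_k,\qquad
H_1=\frac N8\sum J_{ijkl}\Tr\psi_i\psi_j\psi_k\psi_l .
\end{equation}
Here $g$ is the 't Hooft coupling and $J$ is a real, totally antisymmetric tensor. The mass matrix $M$, which may vanish, is real and antisymmetric, and the rotations $e^{tM}$ are required to leave $J$ invariant. Thus $[H_0,H_1]=0$. Entries of different flavors anticommute, so the equations of motion contain no ordering terms:
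\begin{equation}\label{eom}
[H_0,\psi_l]=i\sum_jM_{jl}\psi_j,\qquad [H_1,\psi_l]=J_l(\psi,\psi,\psi),
\end{equation}
where $J_l(x,y,z)=\sum J_{ijkl}\,x_iy_jz_k$. These formulas define commuting derivations $\delta_0,\delta_1$ of the algebra of non-commutative polynomials in the letters $\psi_i$. We put $\delta=\delta_0+g\delta_1$. The thermal state and the fluctuation of a single trace are
\begin{equation}
\omega(X)=\frac{\tau(e^{-\beta H}X)}{\tau(e^{-\beta H})},\qquad
\Phi(F)=\Tr F(\psi)-\omega(\Tr F(\psi)).
\end{equation}
The observables are the $\Phi(F)$ with $F$ an even polynomial.

To state our condition on $J$, define
\begin{equation}
V:\mc^D\to(\mc^D)^{\otimes3},\qquad Ve_l=\sum J_{ijkl}\,e_i\otimes e_j\otimes e_k .
\end{equation}
Let $W=(V^*\otimes1)(1\otimes V)$, an operator on $\mc^D\otimes\mc^D$, and let $E$ be the orthogonal projection onto $\sum e_i\otimes e_i$. Fix $\eps=10^{-3}$. We call $J$ {\em admissible} if there is an orthogonal projection $P\ge E$ on $\mc^D\otimes\mc^D$ such that the following hold.
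\begin{enumerate}
\item[(j1)] $\|V^*V-1\|<\eps$.
\item[(j2)] $W+W^*>-2E-\frac43(P-E)-2\eps$.
\item[(j3)] Consider the following four maps defined on $(\mc^D)^{\otimes5}$: $V^*$ acting on the factors $1,2,3$; $P$ on $2,3$; $P$ on $3,4$; and $V^*$ on $3,4,5$. Any two different ones, $X$ and $Y$, satisfy $\|XY^*\|<\eps$.
\end{enumerate}
These conditions are open in $J$. Since $\|(E\otimes1)(1\otimes E)\|=1/D$, they imply $D>1000$.

An example is obtained from the affine space ${\mathbb F}_4^d$, which has $n=4^d$ points. Every line has four points, and any two points lie on exactly one line. Choose an ordering of each line. If $(x,y,z,w)$ is a permutation of a line, let $J'_{xyzw}$ be its sign divided by $\sqrt{2(n-1)}$, and otherwise let $J'_{xyzw}=0$. On $\mc^2$ let $J''_{ijkl}=(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})/\sqrt{12}$. The tensor $J=J'\otimes J''$ is totally antisymmetric, with $D=2n$. It is invariant under the rotations of the second factor, so $M$ may be any multiple of their generator. The model then describes $n$ complex fermionic matrices of equal mass.

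\begin{lem}
The tensor $J'\otimes J''$ is admissible for $d\ge6$.
\end{lem}
\begin{proof}
Primes refer to the two factors, and $\sigma$ denotes the flip. Two points of a line determine the other two, so
\begin{equation}
\sum_{x,y}J'_{xyzw}J'_{xyz'w'}=\frac{\delta_{zz'}\delta_{ww'}-\delta_{zw'}\delta_{wz'}}{n-1}.
\end{equation}
It follows that $V'$ is an isometry and that $W'=-E'+(\sigma-E')/(n-1)$. It also follows that $J'$, read as a map from two of its indices to the other two, has norm $\sqrt{2/(n-1)}$. Direct contraction shows that $V''$ is an isometry and that $W''=\frac12+\frac16\sigma+\frac13E''$. The latter equals $1$ on the range of $E''$ and has the eigenvalues $\frac23,\frac13$ on the complement. Hence (j1) and (j2) hold with $P=E'\otimes1$.

The products in (j3) vanish by antisymmetry if $P$ acts on two of the factors on which $V^*$ acts. In the other cases the two maps share one factor. The primed part of the product is then a composition of two maps, each of which is either $J'$ read as above or the unit vector in the range of $E'$ read as a matrix of norm $n^{-1/2}$. The unprimed parts are contractions. So the norm is at most $2/(n-1)<\eps$.
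\end{proof}

\begin{thm}\label{main}
Let $J$ be admissible. There is an $\eta_0>0$, depending only on $J$, such that the following hold whenever $g\neq0$, $\beta>0$ and
\begin{equation}
\eta\equiv\beta(\|M\|+|g|)\le\eta_0 .
\end{equation}
\begin{enumerate}
\item[(i)] For even polynomials $F_j$, the moments $\omega(\Phi(F_1)\cdots\Phi(F_k))$ converge as $N\to\infty$, and the limits obey Wick's rule. Let $\Hi$ be the Hilbert space spanned by the classes $[F]$ with scalar product $\lim\omega(\Phi(F)^*\Phi(G))$. There is a self-adjoint operator $L$ on $\Hi$ such that, for all $t\in\mr$,
\begin{equation}
\lim_{N\to\infty}\omega\big(\Phi(F)^*e^{itH}\Phi(G)e^{-itH}\big)=\langle[F],e^{itL}[G]\rangle .
\end{equation}
\item[(ii)] The absolutely continuous subspace of $L$ contains a vector $\chi\ne0$ such that, for every $F$, the function $\langle[F],e^{itL}\chi\rangle$ decays faster than any exponential as $t\to+\infty$. For every $F$ outside the hyperplane $\langle[F],\chi\rangle=0$, the absolutely continuous part of the spectral measure of $[F]$ has a density that is positive almost everywhere on $\mr$.
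\item[(iii)] Let $\M$ be the von Neumann algebra on the bosonic Fock space over $\Hi$ that is generated by the Weyl operators of the vectors $[F]$ with $F=F^*$. Then $\M$ is the tensor product of an abelian algebra, associated with $\ker L$, and a factor of type III$_1$.
\end{enumerate}
\end{thm}

By (i), $\M$ is the large $N$ algebra of~\cite{ll}. There is no lower bound on $|g|/\|M\|$ in the theorem, whereas at $g=0$ the spectrum of $L$ is pure point. By (ii) and the Riemann--Lebesgue lemma, the autocorrelation function of a generic operator has no recurrences at $N=\infty$: at late times its modulus stays below its initial value by a definite amount.

The sign of $g$ can be absorbed into $J$, so we assume $g>0$. Below, $K$ denotes constants that depend only on $J$ and on any subscripts shown, and $\eta$ is taken as small as needed.

\section{Construction of the fluctuation fields}

For a power series $F=\sum F_ww$ in finitely many non-commuting letters, put $\|F\|_R=\sum|F_w|R^{|w|}$, where $|w|$ is the length of the word $w$. The coefficients of our series never depend on $N$. We write $F=O(\eta)$ if, for each $R$, we have $\|F\|_R\le K_R\eta$ once $\eta$ is small enough. Only finitely many values of $R$ will be used. This class is stable under multiplication by polynomials, under $\delta_1$, and under substitutions of the form $x\mapsto x+O(\eta)$. By the contraction principle, such a substitution has an inverse of the same form.

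Counting the terms in the Leibniz rule gives
\begin{equation}\label{an}
\|\delta^kF\|_R\le k!\,K_R^k(\|M\|+|g|)^k\,\|F\|_{2R},
\end{equation}
and likewise for $\delta_1$. In particular $e^{z\delta}\psi_i=\psi_i+O(\eta)$ for $|z|\le\beta$. The next lemma allows us to evaluate such series at finite $N$. The symbol $T$ denotes transposition of the colors only.

\begin{lem}\label{norms}
(a) $\|\psi_i\|\le2$ and $\|\psi_i^T\|\le2$.

(b) If the entries of a matrix $X$ have degree at most $n$ in the generators of a Clifford algebra, then $\|X^T\|\le4^n\|X\|$.
\end{lem}
\begin{proof}
(a) For a fixed flavor, $\psi^2=1+2Q/N$ with $Q_{\mu\nu}=\frac N4[\psi_{\mu\sigma},\psi_{\sigma\nu}]$. The $Q_{\mu\nu}$ form a unitary representation of the matrix units of $\mathfrak{gl}_N$. Each diagonal entry is a sum of $N-1$ terms of norm $1/2$, so all components of all weights are bounded by $(N-1)/2$. In an irreducible representation of highest weight $\lambda$, the eigenvalues of the matrix $Q$ are among the numbers $\lambda_k+N-k$, $1\le k\le N$~\cite{gr}. Hence $\psi^2\le4$. The entries of $\psi^T$ also obey~\eqref{car}.

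(b) Decompose $X=\sum_{k\le n}X_k$ by degree in a set of anticommuting self-adjoint generators, and put $X(z)=\sum z^kX_k$. For $z\in[-1,1]$, $X(z)$ is an average of the automorphisms that flip the signs of the generators independently. So $\|X(z)\|\le\|X\|$ there. Bernstein's inequality for polynomials gives $\|X(\pm i)\|\le(1+\sqrt2)^n\|X\|$. Reversing the order of the generators multiplies $X_k$ by $(-1)^{k(k-1)/2}$, and so sends $X$ to $\frac{1-i}2X(i)+\frac{1+i}2X(-i)$. This reversal composed with $T$ is a $*$-antiautomorphism, hence isometric. Thus $\|X^T\|\le\sqrt2(1+\sqrt2)^n\|X\|$, which proves (b) for $n\ge1$. The case $n=0$ is trivial.
\end{proof}

We now double the system. Let $\K$ be $\mathfrak C$ with the scalar product $\tau(X^*Y)$. Let $\psi_i$ act by left multiplication, and put $\tilde\psi_{i,\mu\nu}X=\pi(X)\psi_{i,\mu\nu}$, where $\pi$ is the parity automorphism. The matrices $\psi_j$ and $i\tilde\psi_j$ together obey~\eqref{car} with $2D$ flavors. We call
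\begin{equation}
c_i=\tfrac12(\psi_i-\tilde\psi_i),\qquad c_i^*=\tfrac12(\psi_i+\tilde\psi_i)
\end{equation}
the {\em doubled letters}. They and their transposes have norm at most $2$. Their only non-zero anticommutators are $\{c_{i,\mu\nu},c^*_{j,\kappa\lambda}\}=N^{-1}\delta_{ij}\delta_{\mu\lambda}\delta_{\nu\kappa}$, and the joint kernel of the entries of the $c_i$ is $\mc1$.

Let ${\sf L}X=[H_1,X]$. The matrices $\tilde\psi_l$ obey the same equation of motion as the $\psi_l$, namely $[{\sf L},\tilde\psi_l]=J_l(\tilde\psi,\tilde\psi,\tilde\psi)$. Hence $[{\sf L},\cdot\,]$ extends $\delta_1$ to the doubled letters:
\begin{align}
\delta_1c_l&=J_l(c,c,c)+J_l(c^*,c^*,c)+J_l(c^*,c,c^*)+J_l(c,c^*,c^*),\label{dc}\\
\delta_1c_l^*&=J_l(c^*,c^*,c^*)+J_l(c^*,c,c)+J_l(c,c^*,c)+J_l(c,c,c^*).\label{dcs}
\end{align}
Let $S$ be right multiplication by $e^{-\beta H/2}$, and let $\Omega=S1/\|S1\|$. This vector represents $\omega$. The operator $S$ is positive and commutes with $\sf L$ and $\psi$, and $S\tilde\psi_iS^{-1}$ is the series $e^{\beta\delta/2}\psi_i$ evaluated on $\tilde\psi$. We put
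\begin{equation}
b_i=Sc_iS^{-1}=c_i+O(\eta).
\end{equation}
The entries of the $b_i$ anticommute with each other, and their joint kernel is $\mc\Omega$. For $X\in\mathfrak C$ acting from the left, we have $[b_i,X\}=\frac12[\psi_i,X\}$, where $[\cdot,\cdot\}$ is the graded commutator.

Let $\K'$ be the space of $N\times N$ matrices with entries in $\K$, with the scalar product $N^{-1}\langle Z_{\mu\nu},Z'_{\mu\nu}\rangle$. Operators on $\K$ act on it entrywise, and $\Omega$ also denotes the unit matrix times $\Omega$. A matrix of operators $X$ acts on $\K'$ in two ways,
\begin{equation}
(\ell(X)Z)_{\mu\nu}=X_{\mu\sigma}Z_{\sigma\nu},\qquad (r(X)Z)_{\mu\nu}=X_{\sigma\nu}Z_{\mu\sigma},
\end{equation}
with norms $\|X\|$ and $\|X^T\|$ respectively. We often write $X$ for $\ell(X)$. Define $\nabla:\K\to(\K')^D$ and $\E$ by
\begin{equation}
(\nabla\phi)_i=Nb_i\phi,\qquad \nabla^*Z=\sum_i\Tr b_i^*Z_i,\qquad \E=\nabla^*\nabla=N\sum_i\Tr b_i^*b_i .
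\end{equation}

\begin{lem}\label{basic}
(a) For series $F,G$ of definite parity in the doubled letters, $\|[\Tr F,G\}\|\le N^{-1}\|F\|_{64}\|G\|_{64}$.

(b) There are coefficients $C^{ij}_{uv}$, indexed by words $u,v$, such that $\sum C^{ij}_{uv}\,u\otimes v=\delta_{ij}1\otimes1+O(\eta)$ and
\begin{equation}\label{bb}
N\{b_{i,\mu\nu},b^*_{j,\lambda\kappa}\}=\sum_{u,v}C^{ij}_{uv}\,u_{\mu\kappa}v_{\lambda\nu}.
\end{equation}

(c) For $\phi\perp\Omega$ and $Z\in(\K')^D$,
\begin{equation}\label{boch}
\|\phi\|^2\le2\|\nabla\phi\|^2,\qquad \|\nabla^*Z\|^2\le2\|Z\|^2+\langle Z,\E Z\rangle .
\end{equation}
\end{lem}
\begin{proof}
(a) Let $w$ be a word of length $n$ and $\xi$ a letter. Then $N[\Tr w,\xi_{\mu\nu}\}$ is a sum of at most $n$ terms $\pm u_{\sigma\nu}v_{\mu\sigma}=\pm((u^Tv^T)^T)_{\mu\nu}$, with $|u|+|v|=n-1$. Each has norm at most $32^n$ by lemma~\ref{norms}. The Leibniz rule in $G$ gives the claim.

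(b) We have $\{b,b^*\}=S^{-1}\{S^2cS^{-2},c^*\}S$. Expand the series $S^2c_iS^{-2}=c_i+O(\eta)$. Each factorization $uc_jv$ of one of its words contributes $\pm N^{-1}u_{\mu\kappa}v_{\lambda\nu}$. Conjugation by $S^{-1}$ is a substitution of the form $\xi\mapsto\xi+O(\eta)$.

(c) Put ${\sf b}_I=\sqrt Nb_{i,\mu\nu}$ for $I=(i,\mu,\nu)$, and $\Gamma_{II'}=\{{\sf b}_I,{\sf b}_{I'}^*\}$. By (b), $\Gamma$ is the operator on $(\K')^D$ with blocks $\sum C^{ij}_{uv}\ell(u)r(v)$. Lemma~\ref{norms} gives $\|r(v)\|\le8^{|v|}$, so $\|\Gamma-1\|\le1/2$. Now
\[
\E^2=\nabla^*\Gamma\nabla+\sum({\sf b}_{I'}{\sf b}_I)^*{\sf b}_{I'}{\sf b}_I\ge\tfrac12\E ,
\]
and $\ker\E=\mc\Omega$. This proves the first inequality. The second follows from the Cauchy--Schwarz inequality and
\[
\|\nabla^*Z\|^2=\langle Z,\Gamma Z\rangle-N^{-1}\sum\langle{\sf b}_{I'}Z_I,{\sf b}_IZ_{I'}\rangle .\qedhere
\]
\end{proof}

Parts (a) and (c) give, for every series $F$ in the doubled letters,
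\begin{equation}\label{var}
\|(\Tr F-\langle\Omega,\Tr F\,\Omega\rangle)\Omega\|\le K\|F\|_{64},\qquad \|[\E,F]\|\le K\|F\|_{64}.
\end{equation}
Together with (a), this yields {\em factorization}: on any vector $G\Omega$, a normalized trace $\tr F$ may be replaced by its expectation value, with an error $O(1/N)$.

We call a finite linear combination of terms $N^{-k}(\tr u_1)\cdots(\tr u_j)\,w$, $k\ge0$, a {\em trace polynomial}. Consider a product of matrix entries whose colors form one open line and some closed loops, with a factor $1/N$ for each loop. Whatever the order of the operators, this is a trace polynomial. Indeed, exchanging two neighboring operators produces a term with two operators fewer, a factor $1/N$, and at most one more loop. In particular, $N[\Tr F,Y\}$ is a trace polynomial if $F$ is a polynomial and $Y$ a trace polynomial.

\begin{prop}\label{clt}
Part (i) of theorem~\ref{main} holds.
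\end{prop}
\begin{proof}
All series in this proof are in the letters $\psi_i$. We first show by induction on $k$ that $\Phi(G_1)\cdots\Phi(G_k)\Omega$ is bounded in $N$, for polynomials $G_j$ of either parity. Its component along $\Omega$ is bounded by the Cauchy--Schwarz inequality and the induction hypothesis. By the Leibniz rule and the preceding remark, its image under $\nabla$ is a finite sum of trace polynomials applied to products of fewer than $k$ factors. So~\eqref{boch} completes the induction.

Let $\psi_i'=e^{\beta\delta}\psi_i$, let $w$ be an odd word, and let $X\in\mathfrak C$ be even. The KMS condition, applied to $\{\psi_{i,\mu\nu},w_{\nu\mu}X\}$, gives the loop equation
\begin{multline}\label{loop}
\omega(\Tr(\psi_iw)X)=\tfrac12\omega\big(\Tr((\psi_i-\psi_i')w)X\big)\\
+\frac1N\sum_{w=u\psi_iv}(-1)^{|u|}\omega(\Tr u\,\Tr v\,X)+\tfrac12\omega\big(\Tr(w[X,\psi_i])\big).
\end{multline}
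Let $\varphi,\varphi'$ be two limit points of the functionals $\omega(\tr\cdot\,)$. They vanish on odd words and are bounded by $2^{|w|}$ on a word $w$. Define a linear map on even series by $\Theta1=0$ and
\[
\Theta(\psi_iw)=\tfrac12(\psi_i-\psi_i')w+\sum_{w=u\psi_iv}\big(\varphi(u)v+\varphi'(v)u\big).
\]
For $R=128$, its norm with respect to $\|\cdot\|_R$ is at most $K\eta+2R^{-2}\sum_j(2/R)^j<1$. Equation~\eqref{loop} with $X=1$, together with factorization, gives $(\varphi-\varphi')\circ(1-\Theta)=0$. Hence $\varphi=\varphi'$.

Next, take $X$ to be $\Phi(G_1)\cdots\Phi(G_k)$ minus its expectation value, with even $G_j$. Write each trace in the second term on the right of~\eqref{loop} as its mean plus its fluctuation. The product of the two fluctuations contributes $O(1/N)$. In the last term use the Leibniz rule and factorization. For every even word $F$ we obtain
\[
\omega\Big(\Phi((1-\Theta)F)\prod_j\Phi(G_j)\Big)=\sum_jc(F,G_j)\,\omega\Big(\prod_{l\ne j}\Phi(G_l)\Big)+o(1),
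\]
with constants $c(F,G)$ determined by $\varphi$. By~\eqref{var}, the functionals $F\mapsto\omega(\Phi(F)\prod\Phi(G_j))$ are bounded with respect to $\|\cdot\|_{128}$, uniformly in $N$. Since $1-\Theta$ is invertible, the case $k=1$ shows that the covariance converges. The general case then gives Wick's rule by induction.

The map $[F]\mapsto[\delta F]$ is symmetric. By~\eqref{an} and~\eqref{var}, all $[F]$ are analytic vectors for it, so its closure $L$ is self-adjoint. The moments of the spectral measures at finite $N$ converge to those of $L$, and these determine the measure. Hence the spectral measures converge weakly, and their Fourier transforms converge for all $t$.
\end{proof}

In the same way $\delta_1$ defines a self-adjoint operator $L_1$ on $\Hi$, for which the vectors $[F]$ form a core. Every polynomial is a finite sum of eigenvectors of $\delta_0$, and
\begin{equation}\label{split}
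e^{itL}[F]=e^{it\lambda}e^{itgL_1}[F]\qquad\text{if }\delta_0F=\lambda F .
\end{equation}
So it is enough to study $L_1$.

\section{Fock representation of the matrix observables}

Fix a subsequence along which $\varphi(w)=\lim\langle\Omega,\tr w\,\Omega\rangle$ exists for all words $w$ in the doubled letters. For a series $F$, regard $F\Omega$ as a sequence of vectors in $\K'$. Let $\F$ be the Hilbert space obtained by completing the space of these sequences in the seminorm $\lim_N\|\cdot\|$. Series act on $\F$ as bounded operators. By factorization, a trace polynomial applied to $\Omega$ also defines a vector in $\F$. The limit of $\sf L$ is the symmetric operator $\Li F\Omega=(\delta_1F)\Omega$.

\begin{lem}\label{fock}
There are odd series $a_i=c_i+O(\eta)$ that satisfy $a_i\Omega=0$ and $a_ia_j^*=\delta_{ij}$ on $\F$. The vectors $a_{i_1}^*\cdots a_{i_n}^*\Omega$ form an orthonormal basis, so that
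\begin{equation}
\F=\bigoplus_{n\ge0}(\mc^D)^{\otimes n}.
\end{equation}
\end{lem}
\begin{proof}
By~\eqref{bb}, $b_ib_j^*=\sum C^{ij}_{uv}\,u\,\tr v-X$, where $X_{\mu\nu}=b^*_{j,\sigma\nu}b_{i,\mu\sigma}$. The Cauchy--Schwarz inequality gives
\[
|\langle Z',XZ\rangle|\le N^{-1}\langle Z',\E Z'\rangle^{1/2}\langle Z,\E Z\rangle^{1/2}.
\]
For vectors of the form $F\Omega$ this tends to zero by~\eqref{var}. Hence $b_ib_j^*={\sf G}_{ij}$ on $\F$, where ${\sf G}_{ij}=\sum C^{ij}_{uv}\varphi(v)u=\delta_{ij}+O(\eta)$. We may replace the matrix of series $\sf G$ by its hermitian part. Then $a={\sf G}^{-1/2}b$, defined by the binomial series, obeys the stated relations, and these imply orthonormality. Inverting the substitution, we can write $c_i=a_i+O(\eta)$ as a series in $a,a^*$. Every word in $a,a^*$ maps $\Omega$ to zero or to a basis vector, which proves completeness.
\end{proof}

We think of the summand $(\mc^D)^{\otimes n}$ as a chain of $n$ sites. Let $\N$ be the length operator and $\Lambda=\N+1$. Let $h=(h_{kl})$ be a family of maps $h_{kl}:(\mc^D)^{\otimes l}\to(\mc^D)^{\otimes k}$, and put $\|h\|_R=\sum R^{k+l}\|h_{kl}\|$. The {\em bulk operator} $\Sigma(h)$ is the sum of all $h_{kl}$, applied to all intervals of $l$ consecutive sites that fit into the chain. Here we require $l\ge1$. A {\em boundary operator} is defined in the same way, with $l\ge0$, but using only the interval at the left end, or only the one at the right end. We also allow a factor $(-1)^\N$ in a boundary operator.

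For an operator $X$ on $\F$, let $X_j$ be the part that changes the length by $j$. The norm $\tn X=\sum_je^{|j|}\|X_j\|$ is submultiplicative. A boundary operator satisfies $\tn X\le\|h\|_3$, and a bulk operator satisfies $\tn{X\Lambda^{-1}}\le\|h\|_3$. If $\tn{X\Lambda^{-1}}\le1$, then considering each $X_j$ separately gives, for $p\ge0$ and $0\le\alpha'<\alpha\le1$,
\begin{equation}\label{loc}
\begin{gathered}
\|\Lambda^{-1/2}X\Lambda^{-1/2}\|\le K,\qquad \|\Lambda^pX\Lambda^{-p}-X\|\le K_p,\\
\|e^{\alpha'\N}Xe^{-\alpha\N}\|\le K/(\alpha-\alpha').
\end{gathered}
\end{equation}
By the last bound, the exponential series of $zX$ maps $\dom e^{\alpha\N}$ to $\dom e^{\alpha'\N}$ for $|z|\le(\alpha-\alpha')/K$. In particular, vectors of finite length are analytic for $X$, and $X$ is essentially self-adjoint on them if it is symmetric.

\begin{lem}\label{local}
(a) $\Li=\Sigma(V)+\Sigma(V^*)+\Sigma(h)$ with $\|h\|_R\le K_R\eta$.

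(b) For each doubled letter $\xi$, $\ell(\xi)$ and $r(\xi)$ act on $\F$ as boundary operators with $\|h\|_R\le K_R$.

(c) At finite $N$ we have ${\sf L}\nabla-\nabla{\sf L}=\A\nabla$. Here $\A$ is a $D\times D$ matrix of series in the operators $\ell(\xi),r(\xi)$, equal to a fixed polynomial plus $O(\eta)$.
\end{lem}
\begin{proof}
(a) On a basis vector, $\Li$ replaces each factor $a_l^*$ in turn by $\delta_1a_l^*$. This series is the right side of~\eqref{dcs}, with $a$ in place of $c$, plus $O(\eta)$. By the relations of lemma~\ref{fock}, every word reduces to zero or to a word of no greater length with all $a^*$ to the left of all $a$. Such a word, inserted in place of $a_l^*$, removes that site and some sites to its right and creates new ones. It therefore gives a bulk operator. The last two terms in~\eqref{dcs} contain $a_ia_j^*$ with $i\ne j$ and vanish. The first two give $\Sigma(V)$ and $\Sigma(V^*)$.

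(b) For $\ell(\xi)$ this follows from the same reduction. Let $\Pi Z=(\tr Z)1$. Then $\{r(c_i),\ell(c_j^*)\}=\{r(c_i^*),\ell(c_j)\}=\delta_{ij}\Pi$, and the other mixed anticommutators vanish. By factorization, $\Pi$ acts on $\F$ as the projection onto $\Omega$. Since $r(\xi)\Omega=\xi\Omega$, the operator $r(\xi)$ also acts on $\F$. Moreover $r(\xi)a_j^*=-a_j^*r(\xi)+\Xi_j$, where $\Xi_j$ is a sum of terms $\pm u\Pi v$ over factorizations of the words in $a_j^*$. Thus $r(\xi)$ maps $e_{i_1}\otimes\dots\otimes e_{i_n}$ to
\begin{multline*}
(-1)^ne_{i_1}\otimes\dots\otimes e_{i_n}\otimes\xi\Omega\\
+\sum_k(-1)^{k-1}e_{i_1}\otimes\dots\otimes e_{i_{k-1}}\otimes\Xi_{i_k}(e_{i_{k+1}}\otimes\dots\otimes e_{i_n}).
\end{multline*}
This is a boundary operator at the right end. The norm bound holds because the components of length $k$ of $u\Omega$ satisfy $\sum_kR^k\|(u\Omega)_k\|\le(2R)^{|u|}$, and likewise for $v^*\Omega$.

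(c) Every term in~\eqref{dc} contains a factor $c$. Since the three flavors are different, its entries can be moved to the right at the cost of a sign. This proves (c) for $c$ in place of $b$, with a quadratic polynomial in $\ell(\xi),r(\xi)$. Now conjugate with $S$. Since $\ell$ is multiplicative, $S\ell(\xi)S^{-1}$ is the series $S\xi S^{-1}$ evaluated on the $\ell(\xi)$. The same holds for $r$, because antisymmetry gives $r(J_l(\tilde\psi,\tilde\psi,\tilde\psi))=J_l(r(\tilde\psi),r(\tilde\psi),r(\tilde\psi))$, so that the $r(\tilde\psi_l)$ obey the same equations of motion as the $\tilde\psi_l$.
\end{proof}

By (b) and (c), $\A$ and $\A^*$ act on $\F^D$ with $\tn\A=\tn{\A^*}\le K$. We let $\N$ and all bulk operators act on each component of $\F^D$, and define
\begin{equation}
\G=\Li-\A^*,\qquad \U_t=e^{it\G}.
\end{equation}
This is a bounded perturbation of a unitary group. By~\eqref{loc}, $\Lambda^p\G\Lambda^{-p}-\Li$ is bounded. For vectors $Z$ of finite length and small $|t|$ we can therefore apply Gronwall's inequality to $\|\Lambda^p\U_tZ\|^2$. Density and the group law then give, for all $t$,
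\begin{equation}\label{mom}
\|\Lambda^p\U_t\Lambda^{-p}\|\le e^{K_p|t|},\qquad \|\Lambda^p\U_t^*\Lambda^{-p}\|\le e^{K_p|t|}.
\end{equation}

For an even polynomial $F$ in the $\psi_i$, the vector $\nabla\Phi(F)\Omega$ has the components $\frac N2[\psi_i,\Tr F]\Omega$. These are trace polynomials applied to $\Omega$. We denote the limit by $\nabla F\in\F^D$. It lies in the domain of every power of $\Lambda$. The next result lets us close an open chain into a trace.

\begin{prop}\label{close}
There is a linear map ${\sf T}:\dom\Lambda^2\subset\F^D\to\Hi$ such that
\begin{equation}
\langle{\sf T}Z,[F]\rangle=\langle Z,\nabla F\rangle,\qquad \|{\sf T}Z\|\le K\|\Lambda^2Z\| .
\end{equation}
It satisfies $e^{itL_1}{\sf T}Z={\sf T}\,\U_tZ$ for $Z\in\dom\Lambda^4$.
\end{prop}
\begin{proof}
Let $Z$ have length $n$. Represent its components at finite $N$ by $Z_i=\sum_Iz_{i,I}a_I^*\Omega$, where $a_I^*$ is the product along the multi-index $I$. Put $Z_i^{Ij}=\sum_{I'}z_{i,IjI'}a_{I'}^*\Omega$. Since $\E\Omega=0$,
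\[
\langle Z,\E Z\rangle=\sum_{k=0}^{n-1}\sum_{|I|=k}\sum_{i,j}\big\langle(a_I^*)^*Z_i,\,[\E,a_j^*]Z_i^{Ij}\big\rangle .
\]
The commutators are bounded by~\eqref{var}. For each $k$, both $\sum\|(a_I^*)^*Z_i\|^2$ and $\sum\|Z_i^{Ij}\|^2$ converge to $\|Z\|^2$. Hence $\limsup\langle Z,\E Z\rangle\le Kn\|Z\|^2$, and~\eqref{boch} gives
\[
|\langle Z,\nabla F\rangle|\le\limsup\|\nabla^*Z\|\,\|[F]\|\le K\sqrt{n+1}\,\|Z\|\,\|[F]\| .
\]
Summing over $n$ defines ${\sf T}$ and proves the bound.

For $Z$ of finite length, lemma~\ref{local}(c) gives $\langle Z,\nabla\delta_1F\rangle=\langle\G Z,\nabla F\rangle$. Since the $[F]$ form a core, this means $L_1{\sf T}Z={\sf T}\G Z$. The identity extends to $\dom\Lambda^3$ by closure. In view of~\eqref{mom}, $e^{-itL_1}{\sf T}\,\U_tZ$ has derivative zero for $Z\in\dom\Lambda^4$.
\end{proof}

\section{Growth of the chain}

Put $\Li_+=\Sigma(V)$ and $\Li_-=\Sigma(V^*)$. The first operator splits a site into three, and the second merges three sites into one. One might hope that the length is a uniformly convex function of time. This is false: the matrix $\sum\psi_i^2$ generates $U(N)$ and is conserved, so there are arbitrarily long chains that do not evolve. We therefore prove an inequality that only forces growth on chains which are already growing. Define
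\begin{equation}
B=i(\Li_+-\Li_-),\qquad \gamma=\tfrac29,\qquad A=2B-\gamma\N .
\end{equation}
These operators do not depend on $\eta$.

\begin{lem}\label{cone}
$i[A,\Li_++\Li_-]-\gamma A\ge\N/100$ on vectors of finite length.
\end{lem}
\begin{proof}
Let $C=[\Li_-,\Li_+]$. Then $i[\N,\Li_++\Li_-]=2B$ and $i[B,\Li_++\Li_-]=2C$. The left side of the claim is therefore
\begin{equation}\label{lhs}
4(C-\gamma B)+\gamma^2\N .
\end{equation}
Terms in which $V$ and $V^*$ act on disjoint sites cancel in $C$. What remains is
\[
C=\Sigma(V^*V)+\Sigma(W+W^*)+\Sigma(W_3+W_3^*)-\Sigma(VV^*),
\]
where $W_3=(V^*\otimes1\otimes1)(1\otimes1\otimes V)$. By (j3), $\|W_3\|<\eps$. Put $\N'=\N-2\Sigma(E)$. Then (j1) and (j2) give
\begin{equation}\label{C1}
C\ge\N'-\tfrac43\Sigma(P-E)-\Sigma(VV^*)-5\eps\N .
\end{equation}

Fix a site $y$ of a chain. Place the four maps $X$ of (j3) so that their common factor is the site $y$, omitting those that do not fit into the chain. The block matrix with entries $XY^*$ has norm at most $1+4\eps$. Hence $\sum X^*X\le1+4\eps$. When we sum over $y$, each interval occurs twice, once for each of its endpoints. So $2\Sigma(P)+2\Sigma(VV^*)\le(1+4\eps)\N$, that is,
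\begin{equation}\label{pack}
\Sigma(P-E)+\Sigma(VV^*)\le\tfrac12\N'+2\eps\N .
\end{equation}
Inserting this into~\eqref{C1} gives $C\ge\frac13\N'-8\eps\N$.

To bound $B$, let $V_y$ act on the site $y$ and $E_y$ on the sites $y,y+1$, with $E_y=0$ if these do not fit. A cyclic permutation of four indices is odd, so $(V\otimes1+1\otimes V)\sum e_i\otimes e_i=0$. This says $(V_y+V_{y+1})E_y=0$. Consequently
\[
\Li_+=\sum_yV_yQ_y,\qquad Q_y=1-E_{y-1}-E_y .
\]
Since $\|E_{y-1}E_y\|<\eps$, we have $\sum Q_y^2\le\N'+2\eps\N$. The Cauchy--Schwarz inequality and~\eqref{pack} give
\[
B\le\Sigma(VV^*)+\sum_yQ_y^2\le\tfrac32\N'+4\eps\N .
\]
Thus $C-\gamma B\ge-9\eps\N$, and~\eqref{lhs} is at least $(\frac4{81}-36\eps)\N\ge\N/100$.
\end{proof}

We now convert this into a propagation estimate for $\U_t$. Let $f$ be the distribution function of the standard Gaussian, and put $f_s=f(A-s)$. This is a smooth version of the projection onto $A\ge s$.

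\begin{lem}\label{prop}
There are $t_0>0$, $q>1$ and $c>0$, depending only on $J$, such that for all $s\ge0$
\begin{equation}
\|(1-f_{qs})\,\U_{t_0}f_s\|\le Ke^{-cs},\qquad \|\Lambda^pf_s\Lambda^{-p}\|\le K_p .
\end{equation}
\end{lem}
\begin{proof}
We first note that commutators with $A$ preserve locality. Consider the two products of a term of $A$ with a term $h_{kl}$ of a bulk or boundary operator $X$. The placements in which the second map neither touches nor straddles the output of the first cancel. At most $K(k+l+1)$ placements remain. Each of them is again a local term, with $k+l$ increased by at most $4$. Since
\[
\prod_{j<p}(k+l+1+4j)\le8^p\,p!\,2^{k+l},
\]
the $p$-fold commutator ${\rm ad}_A^pX$ is an operator of the same kind as $X$, whose norm $\|\cdot\|_3$ is at most $K^pp!\,\|h\|_6$.

This has two consequences. First, lemmas~\ref{local}(a) and~\ref{cone}, together with~\eqref{loc}, give for small $\eta$
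\begin{equation}\label{cone2}
i[A,\Li]-\gamma A\ge\Lambda/200-1 .
\end{equation}
Second, for small $\theta$ the series $e^{-\theta A}Xe^{\theta A}=\sum_p(-\theta)^p{\rm ad}_A^pX/p!$ converges in $\|\cdot\|_3$. Apply this to $\Li$, and to the operators $\ell(\xi),r(\xi)$ in which $\A^*$ is a series. For small $\eta$ we find
\begin{equation}\label{conj}
e^{-\theta A}\G e^{\theta A}=\Li-\theta[A,\Li]+\theta^2X_\theta+X'_\theta,
\end{equation}
where $\tn{X_\theta\Lambda^{-1}}\le K$ and $\tn{X'_\theta}\le K$. By the remark after~\eqref{loc}, this holds on $\dom e^{\N/2}$ as an identity between convergent power series.

Let $Z$ have finite length, and put
\[
\theta_t=\theta e^{-\gamma t},\qquad Y_t=e^{-\theta_tA}\,\U_te^{\theta A}Z,\qquad 0\le t\le t_0 .
\]
If $\theta>0$ and $t_0$ are small, then $Y_t\in\dom e^{\N/2}$. By~\eqref{cone2} and~\eqref{conj},
\begin{align*}
\tfrac12\tfrac d{dt}\|Y_t\|^2&\le-\theta_t\langle Y_t,(i[A,\Li]-\gamma A)Y_t\rangle+K\theta_t^2\langle Y_t,\Lambda Y_t\rangle+K\|Y_t\|^2\\
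&\le K\|Y_t\|^2,
\end{align*}
provided that $K\theta\le1/200$. Thus $\|Y_{t_0}\|\le K\|Z\|$. The Gaussian tail of $f$ gives $\|(1-f_{qs})e^{\theta_{t_0}A}\|\le Ke^{\theta_{t_0}qs}$, and hence
\begin{equation}\label{pre}
\|(1-f_{qs})\,\U_{t_0}e^{\theta A}Z\|\le Ke^{\theta_{t_0}qs}\|Z\| .
\end{equation}

Let $Z'$ be another vector of finite length. Its spectral measure $\mu$ for $A$ has an exponential moment of some order greater than $2\theta$, if $\theta$ is small. Polynomials are therefore dense in $L^2((1+e^{2\theta x})d\mu(x))$. Polynomials in $A$ preserve finite length, so~\eqref{pre} extends to $Z=e^{-\theta A}f_sZ'$. This vector has norm at most $Ke^{-\theta s}\|Z'\|$. Choosing $1<q<e^{\gamma t_0}$ proves the first claim.

As in~\eqref{mom}, $\Lambda^pA\Lambda^{-p}-A$ is bounded, and Duhamel's formula gives $\|\Lambda^pe^{ixA}\Lambda^{-p}-e^{ixA}\|\le K_p|x|e^{K_p|x|}$. The second claim follows from this and
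\[
f_s=\frac12+{\rm p.v.}\int\frac{e^{ix(A-s)-x^2/2}}{2\pi ix}\,dx .\qedhere
\]
\end{proof}

\section{Outgoing states and the spectrum}

We first construct the vector $\chi$.

\begin{prop}\label{out}
There is a non-zero $\chi\in\Hi$ such that, for every even polynomial $F$, $\langle[F],e^{itL_1}\chi\rangle$ decays faster than any exponential as $t\to+\infty$.
\end{prop}
\begin{proof}
Let $Z\in\F^D$ have finite length, and let $s\ge1$. Both will be chosen below. Put
\[
s_k=q^ks,\qquad Z_0=f_sZ,\qquad Z_{k+1}=f_{s_{k+1}}\U_{t_0}Z_k .
\]
By lemma~\ref{prop} and~\eqref{mom}, the differences $R_k=\U_{t_0}Z_k-Z_{k+1}$ satisfy
\[
\|R_k\|\le K^{k+1}e^{-cs_k}\|Z\|,\qquad \|\Lambda^4R_k\|\le K^{k+1}\|\Lambda^4Z\| .
\]
Interpolating and using proposition~\ref{close}, we get $\|{\sf T}R_k\|\le K^{k+1}e^{-cs_k/2}\|\Lambda^4Z\|$. Hence the limit $\chi=\lim_ke^{-ikt_0L_1}{\sf T}Z_k$ exists, and
\begin{equation}\label{err}
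\|e^{ikt_0L_1}\chi-{\sf T}Z_k\|\le Ke^{-cs_k/4}\|\Lambda^4Z\| .
\end{equation}

Write $t=kt_0+t'$ with $0\le t'\le t_0$. Up to the error~\eqref{err}, $\langle[F],e^{itL_1}\chi\rangle$ equals $\langle\U_{t'}^*\nabla F,Z_k\rangle$. The vector $Z_k$ is $f_{s_k}$ applied to a vector of norm at most $K^k\|Z\|$. For every integer $p$ we have $f(x-s_k)\le K_ps_k^{-p}(1+|x|)^p$, and $\|A^p\Lambda^{-p}\|\le K_p$. So~\eqref{mom} gives
\[
|\langle\U_{t'}^*\nabla F,Z_k\rangle|\le K_p\,K^kq^{-pk}\,\|\Lambda^p\nabla F\|\,\|Z\| .
\]
Since $K$ does not depend on $p$, this proves the decay.

It remains to choose $Z$ and $s$ so that $\chi\ne0$. The vector $Ve_1$ does not involve the flavor $1$. For some flavor $j\ne1$, its components involving $j$ carry at most the fraction $3/(D-1)$ of its squared norm. Remove these components and normalize. This gives a unit vector $\zeta$ that involves neither $1$ nor $j$, with $\langle\zeta,Ve_1\rangle\ge0.9$. For an odd integer $m$ put
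\[
\Psi=2^{-m/2}(e_1+i\zeta)^{\otimes m}\in\F .
\]
The $2^m$ products of factors $e_1$ and $\zeta$ are orthonormal, because the positions of the flavor $1$ distinguish them. In each product the number of other flavors is a multiple of three. If $V$ acts on a site inside a factor $\zeta$, this number increases by one or two, so the result is orthogonal to $\Psi$. Only the action of $V$ on the factors $e_1$ contributes to $\langle\Psi,\Li_+\Psi\rangle$, which therefore equals $-\frac i2m\langle\zeta,Ve_1\rangle$. Hence
\[
\langle\Psi,B\Psi\rangle\ge0.9\,m,\qquad \langle\Psi,\N\Psi\rangle=2m,\qquad \langle\Psi,A\Psi\rangle\ge m .
\]
Also $\|A\Psi\|\le Km$. By the Cauchy--Schwarz inequality, the spectral measure of $\Psi$ gives mass at least $1/K$ to $A\ge m/2$. We take $s=m/2$. Then $\langle\Psi,f_s\Psi\rangle\ge c_0$, with $c_0>0$ independent of $m$ and $\eta$. Let $Z$ have $j$-th component $\Psi$ and no other components.

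By induction on the length, there is an odd polynomial $G$ in the letters of flavor different from $j$, independent of $\eta$, such that $G(a+a^*)\Omega=\Psi$. Since $\psi=a+a^*+O(\eta)$, we have $\|\Lambda^2(G(\psi)\Omega-\Psi)\|\le K_m\eta$. Put $F=\psi_jG$. The flavor $j$ occurs only once in $F$, so $(\nabla F)_j=G(\psi)\Omega$, and
\begin{equation}\label{ov}
{\rm Re}\,\langle{\sf T}Z_0,[F]\rangle={\rm Re}\,\langle f_s\Psi,G(\psi)\Omega\rangle\ge c_0-K_m\eta .
\end{equation}
Next, write $\psi_j=b_j+b_j^*+O(\eta)$ in $\Tr F\,\Omega$. The first term gives zero, since the entries of $b_j$ anticommute with those of $G$. The second gives $\nabla^*$ applied to the vector with $j$-th component $G(\psi)\Omega$. The third is controlled by~\eqref{var}. Thus $\|[F]-{\sf T}Z\|\le K_m\eta$, and so $\|[F]\|\le Km^2+K_m\eta$. Combining this with~\eqref{ov} and with~\eqref{err} for $k=0$, we obtain
\[
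{\rm Re}\,\langle\chi,[F]\rangle\ge c_0-Km^6e^{-cm/8}-K_m\eta .
\]
We fix $m$ large and then take $\eta$ small. The right side is then positive.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}(ii)]
Let $\nu$ be the complex spectral measure defined by
\[
\hat\nu(t)=\int e^{itx}d\nu(x)=\langle[F],e^{itL}\chi\rangle .
\]
By proposition~\ref{out} and~\eqref{split}, $\hat\nu$ decays faster than any exponential as $t\to+\infty$. So do its derivatives, which are functions of the same form with $F$ replaced by $\delta^kF$. Let $\rho$ be smooth, equal to $1$ on $[0,\infty)$ and to $0$ on $(-\infty,-1]$. Then $\rho\hat\nu$ is the Fourier transform of a function $\nu_1$ that is entire and integrable on $\mr$.

The Fourier transform of the finite measure $\nu-\nu_1dx$ vanishes on a half line. By the theorem of F.~and M.~Riesz~\cite{ko}, such a measure is absolutely continuous, and its density is the non-tangential boundary value of a function holomorphic in a half plane. The same is then true of $\nu$. By the Luzin--Privalov theorem~\cite{ko}, such a boundary value is either zero almost everywhere or non-zero almost everywhere.

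Since the $[F]$ are dense, $\chi$ lies in the absolutely continuous subspace. If $\nu(\mr)=\langle[F],\chi\rangle\ne0$, then $|\nu|$ is equivalent to Lebesgue measure. Every null set of the spectral measure of $[F]$ is a null set of $|\nu|$, and hence of Lebesgue measure. This is the assertion.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}(iii)]
Let $\Hi_\mr$ be the closed real span of the $[F]$ with $F=F^*$. It is invariant under $e^{itL}$, and its complex span is dense. The KMS condition for $\omega$ passes to the limit, because the spectral measures converge weakly. So $\Hi_\mr$ is a standard subspace with modular operator $e^{-\beta L}$~\cite{rv}. The modular operator of $\M$ in the Fock vacuum is the second quantization of $e^{-\beta L}$~\cite{eo}.

Decompose $\Hi$ into $\ker L$, the absolutely continuous subspace, and the remainder. The modular conjugation reverses the sign of $L$, so it preserves each summand. Hence $\Hi_\mr$ decomposes as well, and $\M={\mathcal Z}\otimes\M_{\rm ac}\otimes\M_{\rm s}$. The algebra of a standard subspace is abelian if the modular operator is $1$, and it is a factor if $1$ is not an eigenvalue~\cite{ar}. Thus ${\mathcal Z}$ is abelian, and the other two algebras are factors.

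On the Fock space over the absolutely continuous subspace, the vacuum is the only vector invariant under the modular group. So the centralizer of the vacuum state in $\M_{\rm ac}$ is trivial. When the centralizer of a state is a factor, Connes' invariant $S$ equals the spectrum of its modular operator~\cite{co}. By (ii) that spectrum is $[0,\infty)$, so $\M_{\rm ac}$ is of type III$_1$. The tensor product of a type III$_1$ factor with any factor is of type III$_1$~\cite{co}.
\end{proof}

\section{Summary and comparison to other approaches}

We have constructed the algebra of single trace fluctuations of an interacting matrix model at $N=\infty$ and high temperature, with the coupling a real number and the time unrestricted. An arbitrarily weak interaction creates an absolutely continuous spectrum on the whole real line and makes the algebra of type III$_1$. For these models, this proves the high temperature part of the conjecture of~\cite{ll}, and it proves the emergence of the continuum predicted in~\cite{fl}. Power series in the coupling enter only on the thermal time scale $\beta$, where they converge. All information about late times comes from the inequality in lemma~\ref{cone}.

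Several ingredients have a history. Fermionic matrix quantum mechanics in the 't Hooft limit is studied in~\cite{gk}. The Fock representation of planar observables goes back to the master field constructions of~\cite{ha,gg}, and the description of planar dynamics by a spin chain to~\cite{mz}. The contraction argument for the loop equation follows~\cite{gm}. Counting excitations of the doubled system as a measure of operator size is the idea of~\cite{rss,qs}, and a Bochner inequality for fermionic Gibbs states was recently used in~\cite{czz}. The growth of operators has been proposed as a general mechanism of quantum chaos~\cite{pa}, and~\cite{lo} gives rigorous upper bounds on it in a simplified matrix model. A continuous spectrum requires a lower bound valid for all times, which is what section~5 supplies.

That argument is related to Mourre's positive commutator method~\cite{mo} and to the escape functions of hyperbolic dynamics~\cite{fs}. It differs from a Mourre estimate in that $i[A,\Li]$ is not positive; it only dominates $\gamma A$. This is what allows it to coexist with infinitely many conserved charges. The large number of flavors makes overlapping splittings nearly orthogonal, the same effect that leads to melonic limits of matrix models~\cite{fe}. We take no such limit: $D$ is fixed and no planar graph is discarded.

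Three questions are left open. First, the energy and the Casimir operators of $U(N)$ are conserved, and we have not shown that the conserved charges account for the entire singular spectrum. That would be the complete decay of correlations predicted in~\cite{fl}. Second, we have not imposed the singlet constraint, which is argued in~\cite{fl} to be unimportant at high temperature. Third, lemma~\ref{norms} uses Fermi statistics, so the bosonic models of~\cite{ho,fl} would need a substitute for it.

\end{document}
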